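\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\Hloc}{\mathscr{H}_{\mathrm{loc}}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\Cc}{C^\infty_{\mathrm{cpt}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Real}{Re}
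\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Hypoellipticity at characteristic boundary points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the boundary points of a smooth domain at which the Dirichlet problem for a H\"ormander operator $\sum W_j^2+W_0+c$ is hypoelliptic. The criterion is explicit, and nothing is assumed about the step, the drift, or the shape of the characteristic set. In step two, the classical non-characteristic condition turns out to be necessary. In higher step it is not: there are characteristic points at which every solution is smooth. The same criterion describes the points at which all maximally subelliptic Dirichlet problems, for systems of any even order, are hypoelliptic. When it holds on the whole boundary, their heat kernels are smooth up to the boundary.
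\end{abstract}

\section{Introduction}

In this paper we give a necessary and sufficient condition for H\"ormander's hypoellipticity theorem \cite{Hor} to hold up to the boundary in the Dirichlet problem. Smoothness at non-characteristic points is classical \cite{KN65,Der}. Street \cite{StrA,StrG} has recently extended it, with Gaussian bounds for the heat kernel, to maximally subelliptic boundary value problems of any even order. Characteristic points are left out of that theory, in view of the counterexamples of Jerison \cite{Jer}. Yet they are often forced by topology: every smoothly embedded ball in the first Heisenberg group has them. We decide at each such point whether smoothness holds.

The main results are Theorems \ref{T:main} and \ref{T:forms}. Their positive parts rest on one local statement, Theorem \ref{T:tech}.

Let $\N$ be a smooth manifold with boundary, of dimension $n\geq2$. Let $W_0,\ldots,W_r$ be smooth real vector fields on $\N$ which, together with their iterated commutators, span every tangent space (H\"ormander's condition). For $c\in C^\infty(\N;\R)$ put
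\[
L=\sum_{j=1}^rW_j^2+W_0+c.
\]
Fix a defining function $\rho$ for $\partial\N$, positive in $\Int(\N)$. For $1\le i,j\le r$ set
\begin{equation}\label{E:data}
\nu_j=W_j\rho,\qquad q=\sum_{j=1}^r\nu_j^2,\qquad H_{ij}=W_iW_j\rho,\qquad b=W_0\rho,\qquad F=\tr H+b.
\end{equation}
A point $\xi\in\partial\N$ is \emph{characteristic} if $q(\xi)=0$. Following Fichera \cite{Fic}, boundary values are prescribed on the relatively open set
\[
\Gamma=\{\xi\in\partial\N: q(\xi)>0\text{ or }F(\xi)<0\}.
\]

\begin{definition}\label{D:sol}
A \emph{solution} on an open set $O\subseteq\N$ is a bounded real function $u\in C^2(O\cap\Int(\N))$ such that, for some $f,g\in C^\infty(O)$, we have $Lu=f$ and $u$ tends to $g(\xi)$ at each $\xi\in O\cap\Gamma$. A function is \emph{smooth at $\xi$} if, for each $k$, it has a $C^k$ extension to some neighborhood of $\xi$ in $\N$. The Dirichlet problem is \emph{hypoelliptic at $\xi$} if every solution on a neighborhood of $\xi$ is smooth at $\xi$.
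\end{definition}

A function which is smooth at each point of an open set is $C^\infty$ there, so this pointwise notion contains the usual one.

\begin{definition}
A characteristic point $\xi$ is \emph{shielded} if the matrix $H(\xi)$ is symmetric and negative semidefinite, $b(\xi)\le0$, and $H(\xi)$ and $b(\xi)$ are not both zero.
\end{definition}

At a characteristic point, changing $\rho$ multiplies $H$ and $b$ by the same positive number. Thus these notions do not depend on $\rho$. Shielded points lie in $\Gamma$.

\begin{theorem}\label{T:main}
The Dirichlet problem for $L$ is hypoelliptic at $\xi\in\partial\N$ if and only if one of the following holds:
\begin{enumerate}[(i)]
\item $\xi$ is non-characteristic;
\item $\xi$ is shielded;
\item $\xi\notin\overline\Gamma$, so that no boundary condition is imposed near $\xi$.
\end{enumerate}
\end{theorem}

If $W_1,\ldots,W_r$ alone satisfy H\"ormander's condition, they cannot all be tangent to an open piece of $\partial\N$. Then $\overline\Gamma=\partial\N$ and (iii) does not occur. Also, $H(\xi)$ is symmetric exactly when all $[W_i,W_j]$, $1\le i,j\le r$, are tangent to $\partial\N$ at $\xi$. This gives a converse to the theorems of Kohn--Nirenberg and Derridj.

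\begin{corollary}\label{C:steptwo}
Suppose the vectors $W_j(\xi)$ and $[W_i,W_j](\xi)$, $1\le i,j\le r$, span $T_\xi\N$. Then the Dirichlet problem for $L$ is hypoelliptic at $\xi$ if and only if $\xi$ is non-characteristic.
\end{corollary}

In particular, on a Heisenberg group or a contact manifold, smoothness fails at every characteristic point of every smooth domain.

We turn to higher order. Suppose that $\N$ is compact, with a smooth positive density $\mathrm{Vol}$, and that $W_0=0$. For $\alpha\in\{1,\ldots,r\}^k$ write $W^\alpha=W_{\alpha_1}\cdots W_{\alpha_k}$ and $|\alpha|=k$. Given $\kappa,M\ge1$ and smooth complex $M\times M$ matrices $a_{\alpha,\beta}$, consider the form
\[
\Q(f,g)=\sum_{|\alpha|,|\beta|\le\kappa}\langle W^\alpha f,a_{\alpha,\beta}W^\beta g\rangle
\quad\text{and the operator}\quad
P=\sum_{|\alpha|,|\beta|\le\kappa}(W^\alpha)^*a_{\alpha,\beta}W^\beta .
\]
Put $\|w\|_\kappa=\sum_{|\alpha|\le\kappa}\|W^\alpha w\|$, where $\|\cdot\|$ is the $L^2$ norm. As in \cite{StrA,StrG}, we call $\Q$ \emph{maximally subelliptic} if
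\begin{equation}\label{E:Garding}
\|w\|_\kappa^2\le C\Real\langle w,Pw\rangle+C\|w\|^2
\end{equation}
for all $w\in\Cc(\Int(\N);\C^M)$. The Dirichlet condition is imposed by taking for $\Dom(\Q)$ the closure of this space in $\|\cdot\|_\kappa$. Then $\Q$ is closed and sectorial; let $\mathscr P$ be the associated m-sectorial operator. We say $\Q$ is \emph{hypoelliptic at $\xi$} if $u$ is smooth at $\xi$ whenever, for some neighborhood $O$ of $\xi$, we have $\chi u\in\Dom(\Q)$ for all $\chi\in\Cc(O)$ and $Pu\in C^\infty(O;\C^M)$.

\begin{theorem}\label{T:forms}
For $\xi\in\partial\N$ the following are equivalent.
\begin{enumerate}[(a)]
\item Every maximally subelliptic form, for every $\kappa$ and $M$, is hypoelliptic at $\xi$.
\item The form $\sum_j\langle W_jf,W_jg\rangle$ is hypoelliptic at $\xi$.
\item Either $\xi$ is non-characteristic, or $H(\xi)$ is symmetric, negative semidefinite and nonzero.
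\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:heat}
Suppose (c) holds at every boundary point. Then, for every maximally subelliptic form, $\bigcap_l\Dom(\mathscr P^l)\subseteq C^\infty(\N;\C^M)$, and the kernel of $e^{-t\mathscr P}$ is smooth on $(0,\infty)\times\N\times\N$.
\end{corollary}

\begin{remark}
We treat only Dirichlet conditions. When (c) fails, we show that the sub-Laplacian is not hypoelliptic at $\xi$; we do not prove this for each individual higher-order form.
\end{remark}

\begin{example}
Each of the following is read off from \eqref{E:data}.
\begin{enumerate}[(i)]
\item For $\partial_x^2+x^{2k}\partial_y^2$ on the unit disc, the characteristic points are $(0,\pm1)$. If $k=1$, hypoellipticity fails at both. If $k\ge2$, both are shielded and every solution is smooth on the closed disc. On the exterior of the disc, hypoellipticity fails at these points for all $k\geq1$.
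\item For the Martinet fields $\partial_1$ and $\partial_2+x_1^2\partial_3$ on the unit ball of $\R^3$, with $\rho=1-|x|^2$, the characteristic points are the two poles. There $H=-2I$, so Corollary \ref{C:heat} applies.
\item Let $L=\Delta_x-\partial_t$, and let $x_0$ be a critical point of $\varphi$. On $\{t\ge\varphi(x)\}$, hypoellipticity holds at $(x_0,\varphi(x_0))$ if and only if $\varphi''(x_0)\ge0$. On $\{t\le\varphi(x)\}$, it holds if and only if $\varphi$ is constant near $x_0$.
\item For $L=\Delta_v-v\cdot\nabla_x-\partial_t$ on $\{\rho(x)\ge0\}$ we have $H=0$. Hypoellipticity fails precisely on the grazing set $v\cdot\nabla\rho=0$, in agreement with \cite{HJV,KW}.
\end{enumerate}
\end{example}

For general second-order equations with nonnegative characteristic form, smoothness in Fichera's problem was studied by Kohn and Nirenberg \cite{KN67} and by Ole\u{\i}nik and Radkevi\v{c} \cite{OR}. They give sufficient conditions, which depend on the number of derivatives sought. For H\"ormander operators, the non-characteristic case goes back to \cite{KN65,Der}; see \cite{BKS} for the Poisson kernel.

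At characteristic points, the earlier work on higher regularity which is closest to ours treats special operators. Jerison \cite{Jer} analyzed isolated characteristic points on the Heisenberg group and found that solutions can be merely H\"older continuous. See \cite{AT} for recent estimates in that setting. For parabolic equations in closed space-time domains, and some related degenerate equations, see \cite{Kon,KN67,Fei,Dong}. Sharp regularity at the kinetic grazing set is proved in \cite{KW}. Ramil and Rousset \cite{RR} have classified the points which are regular, in the sense of potential theory, for kinetic diffusions in smooth domains. Their criterion also involves $H$ and $b$, but it concerns continuity. We know of no earlier characterization of smoothness for general H\"ormander operators, even in step two.

\subsection{Shielded points}

Start at a characteristic point $\xi$ and follow the vector field $W_0+\sum\dot\omega_j(t)W_j$, where $\omega(0)=0$, $\omega$ has length $O(\delta)$, and $t=O(\delta^2)$. Along this curve,
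\[
\rho=b(\xi)\,t+\sum_{i,j}H_{ij}(\xi)\int_0^t\omega_i\,d\omega_j+O(\delta^3).
\]
The point $\xi$ is shielded exactly when the main term is never positive and does not vanish identically. So, to second order, no such curve enters the domain from a shielded point. We will see that the Taylor series of a solution at such a point is determined by those of $f$ and $g$. At any other characteristic point of $\Gamma$, distant data are felt at a finite order.

\subsection{Outline of the proof}

We may take $g=0$. Both directions turn on the map $v\mapsto L(\rho v)$. For the Laplacian on an ellipsoid, this map and the dimension count in (I) are the classical argument of Fischer; see \cite{Sha}.

\begin{enumerate}[(I)]
\item At a characteristic point the map preserves a filtration, of finite codimension, of the formal power series. If the point lies in $\Gamma$, hypoellipticity makes the map surjective, hence injective. Then every solution of $Lu=0$ vanishes there to infinite order. If the point is not shielded, scaling and the support theorem \cite{SV} give a positive solution which does not. Points of $\overline\Gamma\setminus\Gamma$ are handled by a boundary minimum argument, as in Fichera's maximum principle.
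\item For sufficiency, let $m=\rho+q$, which vanishes exactly on the characteristic set. Each derivative of a solution grows at most like a power of $1/m$. This uses the tangential method of \cite{KN65,Der,StrA}, with polynomial control of the constants.
\item At a shielded point we invert the map modulo $O(m^N)$. We treat $\nu_1,\ldots,\nu_r,\rho$ as independent variables, so that the characteristic set may be an arbitrary closed set.
\item We construct a weight, comparable to $m$, whose square root has arbitrarily small derivatives along $W_1,\ldots,W_r$. It shows that the error left by (III) decays like a high power of $m$. In second order we use a barrier. In higher order we conjugate the form by powers of the weight, in the manner of Davies \cite{Dav}.
\item Interpolation between (II) and (IV) gives smoothness.
\end{enumerate}

\section{Scaling}\label{S:scaling}

\subsection{Coordinates}\label{S:coords}

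Fix $\xi\in\partial\N$. Choose coordinates $x=(y,z)\in\R^{n-1}\times\R$, centered at $\xi$, with $z=\rho$. Extend the vector fields and coefficients from a neighborhood of $0$ to smooth, compactly supported ones on $\R^n$. Let $B$ be a small open ball centered at $0$, of radius less than $1$, such that H\"ormander's condition holds on $2B$. Write $B_+=B\cap\{z>0\}$ and $B_\geq=B\cap\{z\ge0\}$, and similarly for other sets.

When working with $L$ we may, and do, assume
\begin{equation}\label{E:c}
c\le-1\quad\text{on }B.
\end{equation}
Indeed, let $p=1-K|x|^2$ if $W_j(0)\ne0$ for some $j\ge1$. Otherwise $W_0(0)\neq0$, and we let $p=1-Kx\cdot W_0(0)$. For large $K$ we have $Lp\le-p<0$ near $0$. Now
\[
p^{-1}L(pu)=\sum W_j^2u+\Big(W_0+2\sum(W_j\log p)W_j\Big)u+p^{-1}(Lp)\,u.
\]
This operator satisfies H\"ormander's condition, has the same $\nu$ and $H$, and has the same $b$ at characteristic points. We replace $L$ by it and shrink $B$.

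\subsection{The scaling result}

\begin{proposition}\label{P:notflat}
Suppose $0$ is characteristic, $F(0)<0$, and $0$ is not shielded. There is a compact set $\mathcal K_1\subset B_+$ with the following property. If $u\in C^2(B_+)$, $u\ge0$, $Lu\le0$, and $u>0$ on $\mathcal K_1$, then for some $N$ the function $u$ is not $O(|x|^N)$ as $x\to0$.
\end{proposition}

\begin{proof}
Here $H$ and $b$ denote the values at $0$. Let $D_\delta(y,z)=(\delta y,\delta^2z)$. Set $W_j^\delta=\delta D_\delta^*W_j$ for $j\geq1$, and $W_0^\delta=\delta^2D_\delta^*W_0$. Since $\nu(0)=0$, these converge locally in $C^\infty$, as $\delta\to0$, to
\[
W_j^0=e_j\cdot\partial_y+\ell_j(y)\partial_z,\qquad W_0^0=b\,\partial_z,
\]
where $W_j(0)=(e_j,0)$ and $\ell_j(y)=y\cdot\partial_y\nu_j(0)$. Note that $H_{ij}=\ell_j(e_i)$. For smooth $\omega:[0,T]\to\R^r$ with $\omega(0)=0$, the integral curve of $W_0^0+\sum\dot\omega_jW_j^0$ starting at $(y,z)$ is
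\begin{equation}\label{E:curve}
t\mapsto\Big(y+\sum_i\omega_i(t)e_i,\ \ z+bt+\sum_j\ell_j(y)\omega_j(t)+\sum_{i,j}H_{ij}\int_0^t\omega_i\,d\omega_j\Big).
\end{equation}
We claim that $\omega$, $T$, $\lambda>1$ and $x_0=(y_0,z_0)$ can be chosen so that the curve from $x_0$ stays in $\{z>0\}$ and ends at $D_\lambda x_0$. By hypothesis, one of three cases occurs.
\begin{itemize}
\item $b>0$. Take $x_0=(0,1)$, $\omega=0$, $T=3/b$ and $\lambda=2$.
\item $H_{ij}\ne H_{ji}$ for some $i,j$. Take $x_0=(0,1)$, and let $\omega$ be a small loop in the $(i,j)$-plane. At $t=T$ the last sum in \eqref{E:curve} is $H_{ij}-H_{ji}$ times the signed area of the loop, which is positive for one orientation. If the loop is traversed quickly, the curve stays in $\{z>0\}$ and ends at a point $(0,\lambda^2)$ with $\lambda>1$.
\item $h=H\theta\cdot\theta>0$ for some $\theta\in\R^r$. Choose $T$ with $|b|T<h$, and take $\omega=t\theta/T$ and $y_0=\sum\theta_ie_i$. Along the curve, $z$ increases monotonically by $bT+3h/2$. Let $z_0$ be one third of this number, and let $\lambda=2$.
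\end{itemize}

Let $\mathcal K=\{|y-y_0|\le\eta^2,\ |z-z_0|\le\eta\}$. By \eqref{E:curve}, curves from $\mathcal K$ end in $\{|y-\lambda y_0|\le\eta^2,\ |z-\lambda^2z_0|\le\eta+C\eta^2\}$. Fix $\eta$ so small that this set lies in the interior of $D_\lambda\mathcal K$, and that all these curves stay in a bounded open set $O$ with $\overline O\subset\{z>0\}$.

Take $\chi\in\Cc(\R^n)$ equal to $1$ on $O$. For $\delta\ge0$ and $x\in\mathcal K$, let $X$ solve the Stratonovich equation
\[
dX=\sqrt2\sum_{j=1}^r(\chi W_j^\delta)(X)\circ d\mathbf b_j+(\chi W_0^\delta)(X)\,dt,\qquad X_0=x,
\]
where $\mathbf b$ is a Brownian motion in $\R^r$. Let $\pi(\delta,x)$ be the probability that $X$ stays in $O$ up to time $T$ and that $X_T$ lies in the interior of $D_\lambda\mathcal K$. This event is open in path space, and the law of $X$ is weakly continuous in $(\delta,x)$. Hence $\pi$ is lower semicontinuous. The Stroock--Varadhan theorem \cite{SV} says that the support of this law contains every curve obtained by replacing $\mathbf b$ with a smooth path. Thus $\pi(0,\cdot)>0$ on $\mathcal K$. By compactness, $\pi\ge\pi_0>0$ on $[0,\delta_1]\times\mathcal K$ for some $\delta_1>0$.

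Decrease $\delta_1$ so that $D_\delta(\overline O\cup D_\lambda\mathcal K)\subset B_+$ and $\delta^2|c|\le1$ for $0<\delta\le\delta_1$. Put $\mathcal K_1=D_{\delta_1}\mathcal K$. On $O$ we have $\big(\sum(W_j^\delta)^2+W_0^\delta-1\big)(u\circ D_\delta)\le0$. By It\^o's formula, $e^{-t}u(D_\delta X_t)$, stopped when $X$ leaves $O$, is a nonnegative supermartingale. Therefore
\[
\min_{D_\delta\mathcal K}u\ \ge\ e^{-T}\pi_0\min_{D_{\lambda\delta}\mathcal K}u,\qquad0<\delta\le\delta_1.
\]
Iterating, $u\ge(e^{-T}\pi_0)^j\min_{\mathcal K_1}u$ on $D_{\lambda^{-j}}\mathcal K_1$. Since $|x|\lesssim\lambda^{-j}$ on that set, the result follows.
\end{proof}

\section{The main technical theorem}\label{S:tech}

We keep the coordinates of Section \ref{S:coords} and use Lebesgue measure. Lists $\alpha$ always have entries in $\{1,\ldots,r\}$. Let $\HH\subseteq L^2$ be the completion of $\Cc(B_+;\C^M)$ in $\|\cdot\|_\kappa$. Let $\Hloc$ consist of those $u$ with $\chi u\in\HH$ for all $\chi\in\Cc(B)$. Set
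\[
\|g\|_{-\kappa}=\sup\{|\langle\psi,g\rangle|:\psi\in\Cc(B_+;\C^M),\ \|\psi\|_\kappa\le1\}.
\]

\begin{assumption}\label{A:main}
We are given $u_l\in\Hloc$ and $f_l\in C^\infty(B;\C^M)$, for $l\ge0$, with
\[
Pu_l=u_{l+1}+f_l\quad\text{in }B_+,
\]
and one of the following holds.
\begin{enumerate}[(A)]
\item $P=-L$, $M=\kappa=1$, and \eqref{E:c} holds. All functions are real, $u_l=0$ for $l\ge1$, and $u_0$ is continuous on $B_\geq$ and vanishes for $z=0$.
\item $W_0=0$, $P$ comes from a form $\Q$ as in the introduction, and \eqref{E:Garding} holds on $\Cc(B_+;\C^M)$.
\end{enumerate}
\end{assumption}

The sequence $(u_l)$ is there for the sake of Corollary \ref{C:heat}. For a single equation, take $u_l=f_l=0$ for $l\geq1$.

\begin{theorem}\label{T:tech}
Under Assumption \ref{A:main}, if $0$ is non-characteristic or shielded, then $u_0$ is smooth at $0$.
\end{theorem}

The proof is given in Section \ref{S:proof}. In case (A), integration by parts shows that \eqref{E:Garding} holds as well. In both cases we can write
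\[
P=\sum_{|\alpha|\le2\kappa}c_\alpha W^\alpha-W_0 .
\]
Test \eqref{E:Garding} with $w=e^{i\tau\varphi}\chi\mathbf e$, where $\varphi$ is real and $\mathbf e\in\C^M$. Letting $\tau\to\infty$ and then shrinking $\supp\chi$ gives
\begin{equation}\label{E:LH}
(-1)^\kappa\Real\sum_{|\alpha|=2\kappa}\zeta^\alpha\langle\mathbf e,c_\alpha(x)\mathbf e\rangle\gtrsim|\zeta|^{2\kappa}|\mathbf e|^2,\qquad\zeta=(W_1\varphi(x),\ldots,W_r\varphi(x)),
\end{equation}
where $\zeta^\alpha=\zeta_{\alpha_1}\cdots\zeta_{\alpha_{2\kappa}}$. This holds for $x\in B_+$, and by continuity for $x\in B_\geq$. The constant does not depend on $x$ or $\varphi$.

\section{Proofs of the results in the introduction}

\subsection{Existence of solutions}

We use elliptic regularization and barriers, as in \cite{OR}. Put $L_\eps=L+\eps\Delta$. By \eqref{E:c}, the weak maximum principle holds for $L_\eps$ on open subsets of $B$, for every $\eps\ge0$. For $\eps>0$ and $f\in C^\infty(\overline B)$, the equation $L_\eps v=f$ can be solved in $B$, or in $B_+$, with any continuous boundary values \cite[Theorem 6.13]{GT}. The solution is bounded by the larger of $\sup|f|$ and the supremum of $|v|$ on the boundary.

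\begin{lemma}\label{L:energy}
Let $0\le\eps\le1$, and let $u\in C^\infty(B_+)\cap C(B_\geq)$ vanish for $z=0$. Suppose $|u|+|L_\eps u|\le C_1$. Then $u\in\Hloc$, and for $\chi\in\Cc(B)$ the norm $\|\chi u\|_1$ is bounded in terms of $L$, $\chi$ and $C_1$.
\end{lemma}

\begin{proof}
Choose smooth functions $g_t$ with $g_t=0$ on $[-t,t]$, $0\le g_t'\le1$ and $|g_t(\lambda)-\lambda|\le2t$. Let $G_t(\lambda)=\int_0^\lambda g_t$ and $L'=L_\eps-c$. Then
\[
L'G_t(u)\ge g_t(u)L'u+\sum(W_jg_t(u))^2,
\]
and $G_t(u)$ vanishes near $z=0$. Multiply by $\chi^2$, integrate, and move $L'$ onto $\chi^2$ on the left. This shows that the functions $\chi g_t(u)\in\Cc(B_+)$ are bounded in $\HH$. As $t\to0$ they tend to $\chi u$ in $L^2$, and $\HH$ is reflexive.
\end{proof}

\begin{lemma}\label{L:exist}
For each real $f\in C^\infty(\overline B)$ there is a solution $u_f\in\Hloc$ on $B_\geq$ with $Lu_f=f$ and $g=0$. If $f\le0$, then $u_f\ge0$.
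\end{lemma}

\begin{proof}
Solve $L_\eps v_\eps=f$ in $B_+$ with zero boundary values. Let $u_f$ be a weak-$*$ limit in $L^\infty$ along a sequence $\eps\to0$. Then $Lu_f=f$, so $u_f\in C^\infty(B_+)$ by H\"ormander's theorem. Lemma \ref{L:energy} gives $u_f\in\Hloc$, and the maximum principle gives the sign.

Let $x_1=(y_1,0)\in\Gamma\cap B$. We have $L(z-K_1z^2)(x_1)=F(x_1)-2K_1q(x_1)<0$ for large $K_1$. Put $\Phi=K_2(z-K_1z^2)+|y-y_1|^2$, with $K_2$ so large that $L\Phi(x_1)<-2$. On a small closed half-ball about $x_1$, we have $\Phi>0$ except at $x_1$, and $L_\eps\Phi\le-1$ for small $\eps$. The maximum principle gives $|v_\eps|\le C\Phi$ there, uniformly in $\eps$. Hence $u_f$ tends to $0$ at $x_1$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Necessity follows from the next proposition.

\begin{proposition}\label{P:nec}
If $0\in\overline\Gamma$ is characteristic and not shielded, then some $u_f$ is not smooth at $0$.
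\end{proposition}

\begin{proof}
Suppose first that $F(0)\ge0$. Let $u=u_{-1}\geq0$, and suppose $u$ is $C^2$ up to the boundary near $0$. Since $u=0$ on $\Gamma$, we have $u(0)=0$, which is a minimum. So $\partial_yu(0)=0$, $\partial_y^2u(0)\ge0$, and $\gamma=\partial_zu(0)\ge0$. The function $u-\gamma z$ vanishes to second order at $0$, and $W_1(0),\ldots,W_r(0)$ are tangential. Hence $L(u-\gamma z)(0)\ge0$. This gives $-1=Lu(0)\ge\gamma F(0)\ge0$, which is absurd.

Now let $F(0)<0$, and suppose that every $u_f$ is smooth at $0$. Let $\mathscr F_d\subseteq\R[[y,z]]$ consist of the series all of whose monomials $y^\gamma z^j$ have $|\gamma|+2j\ge d$. Because $\nu(0)=0$, we have $W_j\mathscr F_d\subseteq\mathscr F_{d-1}$ for $j\ge1$. Also $W_0\mathscr F_d\subseteq\mathscr F_{d-2}$. So the map $\mathscr Tv=L(zv)$ preserves each $\mathscr F_d$.

Near $0$ the whole boundary lies in $\Gamma$. Thus the Taylor series of $u_f$ has the form $zv$, and $\mathscr Tv$ is the Taylor series of $f$. Letting $f$ run over the polynomials, we see that $\mathscr T$ is surjective on each finite dimensional space $\R[[y,z]]/\mathscr F_d$. It is therefore injective on each of them, and hence on $\R[[y,z]]$. Consequently, if $f=0$ near $0$, then $u_f=O(|x|^N)$ for every $N$.

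Take $\mathcal K_1$ from Proposition \ref{P:notflat}, and take $f\in\Cc(B_+)$ with $f\le0$ everywhere and $f<0$ on $\mathcal K_1$. Then $u_f\ge0$. At an interior zero of $u_f$ we have $Lu_f\ge0$, so $u_f>0$ on $\mathcal K_1$. This contradicts Proposition \ref{P:notflat}.
\end{proof}

\begin{remark}
Regularizing on $B$ instead of $B_+$ gives $v\in C^\infty(B)$ with $Lv=f$. Considering $u_f-v$, we see that smoothness also fails for the equation $Lu=0$ with suitable smooth boundary values.
\end{remark}

We turn to sufficiency. Let $u$ be a solution near $0$. In cases (i) and (ii) we have $0\in\Gamma$. Subtract $g$ and shrink $B$, so that $u$ is continuous on $\overline{B_+}$ and vanishes for $z=0$. By H\"ormander's theorem and Lemma \ref{L:energy}, $u\in\Hloc$, and Theorem \ref{T:tech} applies.

In case (iii), shrink $B$ so that $\overline{B_+}$ lies in the set where $u$ is a solution, and so that $\nu=0$ and $F\ge0$ on $\overline B\cap\{z=0\}$. Extend $f=Lu$ smoothly to $\overline B$. On $B_+$ we have $q\lesssim z^2$ and $-F\lesssim z$, so
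\[
(L-c)(-\log z)=-F/z+q/z^2\le C.
\]
Thus $\Phi=C+1-\log z$ satisfies $L\Phi\le-1$. Let $\theta:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. For small $h>0$, solve $L_\eps v_h=f$ in the \emph{whole} ball $B$, with boundary values $\theta(z/h)u$. Then $|v_h|\le C_1=1+\sup|u|+\sup|f|$. Here we choose $\eps=\eps(h)\in(0,h)$ so small that, on $B\cap\{z>h\}$,
\[
L_\eps\Phi\le-\tfrac12,\qquad|L_\eps(v_h-u)|=\eps|\Delta u|\le C_1/|\log h|.
\]
The maximum principle gives $|v_h-u|\le2C_1\Phi/|\log h|$ on $B\cap\{z>h\}$. So a weak-$*$ limit $v$ of $v_h$, as $h\to0$, equals $u$ on $B_+$ and solves $Lv=f$ in $B$. By H\"ormander's theorem $v\in C^\infty(B)$. \qed

\subsection{Proofs of Theorem \ref{T:forms} and Corollary \ref{C:heat}}

Replacing $y_1$ by a primitive in $y_1$ of the density, we may assume that $\mathrm{Vol}$ is Lebesgue measure in the coordinates of Section \ref{S:coords}. Then (c)$\Rightarrow$(a) is case (B) of Theorem \ref{T:tech}, and (a)$\Rightarrow$(b) is clear. For (b)$\Rightarrow$(c), take $L=-\sum W_j^*W_j$. Its drift is $\sum(\dv W_j)W_j$, so $b=0$ at characteristic points, and $\overline\Gamma=\partial\N$. If (c) fails, Proposition \ref{P:nec} gives a function in $\Hloc$ which violates (b). The multiplication by $p$ used for \eqref{E:c} preserves both $\Hloc$ and smoothness. This proves Theorem \ref{T:forms}.

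For the corollary, let $u\in\bigcap_l\Dom(\mathscr P^l)$. Theorem \ref{T:tech}, with $u_l=\mathscr P^lu$, shows that $u$ is smooth at each boundary point. It is smooth in the interior by Remark \ref{R:interior}. The semigroup $T(t)=e^{-t\mathscr P}$ is holomorphic \cite[Chapter 9, Theorem 1.24]{Kat}, so for $t>0$ it maps $L^2$ into $\bigcap_l\Dom(\mathscr P^l)$. By the closed graph theorem it is bounded from $L^2$ to each $C^k(\N;\C^M)$. Hence $E_t(\xi):f\mapsto T(t)f(\xi)$ depends smoothly on $\xi\in\N$, in operator norm. The adjoint form is also maximally subelliptic, so the same holds for $E'_t(\eta):f\mapsto T(t)^*f(\eta)$. For $t>2t_0>0$ the kernel of $T(t)$ is $E_{t_0}(\xi)\,T(t-2t_0)\,E'_{t_0}(\eta)^*$, which is smooth in $(t,\xi,\eta)$. \qed

\section{Proof of Theorem \ref{T:tech}}\label{S:proof}

Assumption \ref{A:main} is in force throughout this section, and $m=z+q$.

\subsection{Subellipticity and polynomial growth}

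No hypothesis on the point $0$ is needed for the first step.

\begin{proposition}\label{P:growth}
The function $u_0$ is smooth in $B_+$. For each $k$ there are $K$ and $C$ such that $|\partial^\gamma u_0|\le Cm^{-K}$ on $\frac12B_+$ for $|\gamma|\le k$.
\end{proposition}

We treat two regions in parallel, labeled by a function $\omega\in\{z,q\}$. If $\omega=z$, let $\Lambda=(1-\Delta_x)^{1/2}$, extend functions by zero, and take norms over $\R^n$. If $\omega=q$, let $\Lambda=(1-\Delta_y)^{1/2}$ and take norms over $\R^n_+$.

We use H\"ormander's basic estimate \cite[(3.4), proved in Sections 4--5]{Hor}. Write $[v]=\|v\|+\sum_{j\ge1}\|W_jv\|$, with norms over $\R^n$. The estimate says that, for some $\eps_0\in(0,1]$ and all $v\in\Cc(B)$,
\begin{equation}\label{E:Hor}
\|v\|_{H^{\eps_0}(\R^n)}\lesssim[v]+\sup\big\{|\langle\psi,W_0v\rangle|:\psi\in\Cc(2B),\ [\psi]\le1\big\}.
\end{equation}
Put $\eps=\eps_0/5$. Below, $H_0^\kappa$ is the usual Sobolev space.

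\begin{lemma}\label{L:apriori}
For $w\in H_0^\kappa(\R^n_+;\C^M)$ supported in a fixed compact subset of $B$,
\[
\sum_{|\alpha|<\kappa}\|\Lambda^\eps(\omega W^\alpha w)\|\lesssim R:=\|Pw\|_{-\kappa}+\|w\|.
\]
\end{lemma}

\begin{proof}
Both sides are continuous on $H_0^\kappa$, so we may take $w\in\Cc(B_+;\C^M)$. By \eqref{E:Garding}, $\|w\|_\kappa\lesssim R$. In case (B) it remains only to apply \eqref{E:Hor} to $W^\alpha w$.

In case (A), the formula for $P$ also gives $\|W_0w\|_{-1}\lesssim R$. Fix $\chi\in\Cc(B)$ equal to $1$ near the given compact set. For $\psi\in\Cc(2B)$,
\[
\langle\psi,W_0(zw)\rangle=\langle\psi,bw\rangle+\langle z\chi\psi,W_0w\rangle .
\]
The restriction of $z\chi\psi$ to $B_+$ lies in $\HH$, with norm $\lesssim[\psi]$. So \eqref{E:Hor} gives $\|zw\|_{H^{\eps_0}}\lesssim R$, which settles the case $\omega=z$.

For $\omega=q$, expand the identity $\sum_j\int(W_j+\dv W_j)(\nu_jz^{1/2}w^2)=0$. The terms in which $W_j$ falls on $z^{1/2}$ add up to $\frac12\int qz^{-1/2}w^2$, and the others are $O(\|w\|_1^2)$. Hence $\|z^{-1/4}qw\|\lesssim R$. We also have $\|z\Lambda^{\eps_0}(qw)\|\lesssim\|zw\|_{H^{\eps_0}}\lesssim R$. Now take the Fourier transform in $y$, and use that $\lambda^{\eps_0/5}\le z\lambda^{\eps_0}+z^{-1/4}$ for all $\lambda,z>0$.
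\end{proof}

Call a quantity depending on $h\in(0,1]$ \emph{moderate} if it is $O(h^{-C})$ for some $C$. A \emph{cutoff} is a family $\phi=\phi_h$ of smooth scalar or matrix valued functions on $\R^n_\geq$, all of whose $C^k$ norms are moderate, supported in a fixed compact subset of $B_\geq$ and in $\{\omega\ge h/C\}$ for some $C$. Cutoffs are stable under differentiation, multiplication by smooth functions, and division by $\omega$. For each cutoff $\phi$ there is a scalar cutoff $\chi(x)\theta(\omega/h)$ which equals $1$ near $\supp\phi$.

Let $\|v\|_{k,s}=\sum_{j\le k}\|\Lambda^{s-j}\partial_z^jv\|$. Let $\MM^{k,s}$ be the space of distributions $v$ on $B_+$ such that $\|\phi v\|_{k,s}$ is finite and moderate for every cutoff $\phi$. It suffices to check this for scalar $\phi$. Put $\MM^s=\bigcap_k\MM^{k,s}$.

\begin{lemma}\label{L:normal}
Let $D$ be a differential operator with smooth coefficients. If $Du_l\in\MM^{0,s}$, then $Du_l\in\MM^{s'}$ for all $s'<s$.
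\end{lemma}

\begin{proof}
This is trivial for $\omega=z$, so let $\omega=q$. The coefficient of $\partial_z^{2\kappa}$ in $P$ is $p=\sum_{|\alpha|=2\kappa}c_\alpha\nu^\alpha$. By \eqref{E:LH} with $\varphi=z$, we have $|p^{-1}|\lesssim q^{-\kappa}$. So $\phi p^{-1}$ is a cutoff whenever $\phi$ is. Multiplying the equation by it, we obtain cutoffs $\phi_{j,\gamma}$ with
\[
\partial_z^{2\kappa}(\phi u_l)=\sum_{j<2\kappa,\ j+|\gamma|\le2\kappa}\partial_z^j\partial_y^\gamma(\phi_{j,\gamma}u_l)+\phi p^{-1}(u_{l+1}+f_l).
\]
Suppose that all $u_l$ lie in $\MM^{k,s_1}$. Integrate this identity $2\kappa$ times in $z$, starting from $z=1$. Each term on the right keeps at least one integration, so all $u_l$ lie in $\MM^{k+1,s_1-2\kappa}$. If $k\ge2\kappa-1$, we can instead apply $\partial_z^{k+1-2\kappa}$, and find that all $u_l$ lie in $\MM^{k+1,s_1}$. Starting from $\MM^{0,0}$, we get $u_l\in\MM^{-4\kappa^2}$.

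Thus $Du_l\in\MM^{s_1}$ for some $s_1\le s$. On the half-line, $\|g^{(j)}\|\lesssim\mu^j\|g\|+\mu^{j-k}\|g^{(k)}\|$ for $j\le k$ and $\mu>0$. Apply this after a Fourier transform in $y$, with $\mu$ equal to the symbol of $\Lambda^{1+(s-s_1)/k}$. It gives
\[
\|\Lambda^{s-j-j(s-s_1)/k}\partial_z^jv\|\lesssim\|v\|_{0,s}+\|v\|_{k,s_1}.
\]
Take $v=\phi Du_l$, and take $k$ large depending on $j$ and $s-s'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:growth}]
Let $S(s)$ be the statement that $W^\alpha u_l\in\MM^s$ for all $l$ and all $|\alpha|<\kappa$. By Lemma \ref{L:normal}, $S(-1)$ holds. We show that $S(s)$ implies $S(s+\eps/2)$.

We use families of operators depending on $h$ and on $\tau\in(0,1]$. If $\omega=z$, let $\Psi^s$ consist of the pseudodifferential operators with symbols in $S^s_{1,0}$. If $\omega=q$, let it consist of the finite sums $\sum E_j\partial_z^j$, where $E_j$ is such an operator of order $s-j$ in $y$, depending smoothly on $z\geq0$. In both cases each symbol seminorm is to be moderate, uniformly in $\tau$. By the standard calculus, $\Psi^s\Psi^t\subseteq\Psi^{s+t}$ and $[W_j,\Psi^s]\subseteq\Psi^s$. The commutator of a scalar element of $\Psi^s$ with a smooth coefficient or a cutoff lies in $\Psi^{s-1}$. If $E\in\Psi^s$ and $g\in\MM^s$, then $\|E(\phi g)\|$ is moderate for each cutoff $\phi$, uniformly in $\tau$.

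Let $\phi,\phi'$ be scalar cutoffs with $\phi'=1$ near $\supp\phi$. Put
\[
v=\phi u_l,\qquad A=\phi'\Lambda^se^{-\tau\Lambda^2}\in\Psi^s,\qquad w=Av.
\]
We first check that $w\in H_0^\kappa(\R^n_+)$, for fixed $h$ and $\tau$. This is clear if $\omega=z$. If $\omega=q$, then near $\supp\phi$ the field $V=q^{-1}\sum\nu_jW_j$ equals $\partial_z$ plus a vector field in the $y$ directions. So $\partial_z^j=\sum_{i\le j}T_{j,i}V^i$ there, where each $T_{j,i}$ differentiates only in $y$. Since $A$ is smoothing in $y$, the map $\psi\mapsto A(\phi\psi)$ is bounded from $\|\cdot\|_\kappa$ to $H^\kappa(\R^n_+)$. It preserves $\Cc(B_+)$, and $u_l\in\Hloc$. The claim follows.

Next,
\[
Pw=A\phi(u_{l+1}+f_l)+A[P,\phi]u_l+[P,A]v.
\]
The operator $[P,\phi]$ is a sum of products of a cutoff and at most $2\kappa-1$ of the fields $W_1,\ldots,W_r$. The operator $[P,A]$ is a sum of products of smooth coefficients, one element of $\Psi^s$, and at most $2\kappa-1$ of these fields. Here we use that $[c_\alpha,A]W_j$ and $[W_0,A]$ lie in $\Psi^s$. Commuting a field past a factor which is not a field produces a term of the same kind with fewer fields. So we may place at most $\kappa$ fields on the left and fewer than $\kappa$ on the right. Thus $Pw$ is a sum of terms $W^\alpha E(\phi''g)$, where $|\alpha|\le\kappa$, $E\in\Psi^s$, $\phi''$ is a cutoff, and $g$ is either $u_{l+1}+f_l$ or $W^\beta u_l$ with $|\beta|<\kappa$. By $S(s)$, the quantity $\|Pw\|_{-\kappa}+\|w\|$ is moderate, uniformly in $\tau$. By Lemma \ref{L:apriori}, so is $\|\Lambda^\eps(\omega W^\alpha w)\|$ for $|\alpha|<\kappa$.

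Choose $\eps=e_0>e_1>\cdots>e_\kappa=\eps/2$. We show by induction on $i<\kappa$ that $W^\alpha u_l\in\MM^{s+e_{i+1}}$ for $|\alpha|=i$. Commuting $W^\alpha$ past $A$, and then $\omega\phi'$ past $\Lambda^se^{-\tau\Lambda^2}$, gives
\[
\Lambda^{s+e_i}e^{-\tau\Lambda^2}(\omega W^\alpha v)=\Lambda^{e_i}(\omega W^\alpha w)+\sum_{|\beta|<i}E_\beta W^\beta v+EW^\alpha v,
\]
with $E_\beta\in\Psi^{s+e_i}$ and $E\in\Psi^s$. By the inductive hypothesis and $S(s)$, the right-hand side is moderate in $L^2$, uniformly in $\tau$. Let $\tau\to0$, and replace $\phi$ by $\phi/\omega$. The Leibniz rule and the inductive hypothesis then give $W^\alpha u_l\in\MM^{0,s+e_i}$. Lemma \ref{L:normal} completes the induction, and $S(s+\eps/2)$ follows.

Therefore $S(s)$ holds for all $s$. By the Sobolev embedding theorem, every $C^k$ norm of $\phi u_0$ is moderate. Take $\phi=\chi\theta(\omega/h)$, with $\chi=1$ on $\frac12B$ and $\theta=1$ on $[1/2,\infty)$. For $x\in\frac12B_+$, one of the two choices of $\omega$ satisfies $\omega(x)\ge m(x)/2$. With that choice and $h=\min\{1,m(x)/2\}$, we have $\phi=1$ near $x$. This gives the stated bound.
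\end{proof}

\begin{remark}\label{R:interior}
The case $\omega=z$ used no boundary condition. It therefore also proves smoothness at interior points of $\N$, which is known; see \cite{StrA}.
\end{remark}

If $0$ is non-characteristic, then $m(0)>0$, and Proposition \ref{P:growth} already proves Theorem \ref{T:tech}. \emph{From now on we assume that $0$ is shielded.} Replacing $W_1,\ldots,W_r$ by constant orthogonal combinations of them, we may assume
\[
H(0)=-\operatorname{diag}(\lambda_1,\ldots,\lambda_k,0,\ldots,0),\qquad\lambda_i>0 .
\]
Either $k\ge1$ or $b(0)<0$. In case (B), necessarily $k\geq1$.

\subsection{Approximate solutions}

\begin{lemma}\label{L:formal}
For each $N$ there is a ball $B'\subseteq B$, centered at $0$, with the following property. For every $f\in C^\infty(B';\C^M)$ there is $v\in C^\infty(B';\C^M)$ such that $|P(z^\kappa v)-f|\lesssim m^N$ on compact subsets of $B'_\geq$.
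\end{lemma}

\begin{proof}
Let $\II_d$ consist of the finite sums of terms $z^j\nu^\gamma g$, where $g$ is smooth, $\gamma$ is an ordinary multi-index, and $2j+|\gamma|\ge d$. Elements of $\II_d$ are locally $O(m^{d/2})$ for $z\geq0$. We have $W_i\II_d\subseteq\II_{d-1}$ for $i\ge1$.

Introduce independent variables $\theta\in\R^r$, of degree $1$, and $\zeta\in\R$, of degree $2$. Let $\mathcal P_d$ be the finite dimensional space of $\C^M$-valued polynomials in $(\theta,\zeta)$ which are homogeneous of degree $d$. For a smooth map $x\mapsto p_x\in\mathcal P_d$, put $p^\flat(x)=p_x(\nu(x),z)$. Every element of $\II_d$ is of this form modulo $\II_{d+1}$. With $x$ as a parameter, define
\[
Y_i=\sum_jH_{ij}(x)\partial_{\theta_j}+\theta_i\partial_\zeta\quad(1\le i\le r),\qquad Y_0=b(x)\partial_\zeta .
\]
By the chain rule, $W_ip^\flat-(Y_ip)^\flat\in\II_d$ for $i\ge1$, and $W_0p^\flat-(Y_0p)^\flat\in\II_{d-1}$. Recall that $W_0=0$ unless $\kappa=1$. It follows that
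\[
P(z^\kappa p^\flat)-(Tp)^\flat\in\II_{d+1},\qquad\text{where}\quad T_xp=\Big(\sum_{|\alpha|=2\kappa}c_\alpha(x)Y^\alpha-Y_0\Big)(\zeta^\kappa p).
\]
Here $T_x$ is an endomorphism of $\mathcal P_d$ which depends smoothly on $x$. We claim that it is injective at $x=0$, for every $d$. Granting this, $T_x$ is invertible for all $d<2N$ and all $x$ in some ball $B'$. We can then remove the error one degree at a time, until $P(z^\kappa v)-f\in\II_{2N}$.

To prove the claim, set $x=0$ and suppose $T_0p=0$ with $p\ne0$. Write $\theta=(\theta',\theta'')\in\R^k\times\R^{r-k}$. For $i>k$, the operator $Y_i=\theta_i\partial_\zeta$ raises the degree in $\theta''$, while $Y_0,\ldots,Y_k$ do not involve $\theta''$. Let $p'(\theta',\zeta)\ne0$ be the coefficient in $p$ of a monomial in $\theta''$ of lowest degree. Then $U=\zeta^\kappa p'$ satisfies the same equation with $Y_{k+1},\ldots,Y_r$ replaced by zero. Change variables by
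\[
t_i=-\theta_i/\lambda_i\quad(i\le k),\qquad\tau=\zeta+\tfrac12\sum_{i\le k}\lambda_it_i^2 .
\]
Then $Y_i=\partial_{t_i}$ for $1\le i\le k$, and $Y_0=b(0)\partial_\tau$. So
\[
\sum_{\alpha\in\{1,\ldots,k\}^{2\kappa}}c_\alpha(0)\partial_t^\alpha U-b(0)\partial_\tau U=0 .
\]
If $k=0$, then $b(0)<0$ and $U(0)=0$, so $U=0$.

If $k\ge1$, pair the equation with $U$, integrate over the bounded region $\{\zeta>0,\ \tau<1\}$, and take real parts. Since $U=0$ where $\zeta=0$, the last term contributes $-\frac12b(0)\int_{\{\tau=1,\,\zeta>0\}}|U|^2\ge0$. For fixed $\tau$, the set $\{\zeta>0\}$ is an ellipsoid, and $U$ vanishes to order $\kappa$ on its boundary. The extension of $U$ by zero outside this ellipsoid therefore lies in $H^\kappa(\R^k)$. By \eqref{E:LH}, with $\varphi$ running over the linear combinations of $\nu_1,\ldots,\nu_k$, the operator $\sum c_\alpha(0)\partial_t^\alpha$ is strongly elliptic. By Plancherel's theorem, its contribution is $\gtrsim\iint|\nabla_t^\kappa U|^2$. Hence $U=0$ again. This contradicts $p'\neq0$.
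\end{proof}

\subsection{Decay of the remainder}

\begin{lemma}\label{L:weight}
There is a constant $C_0$ with the following property. For every $\eta\in(0,1)$ and every sufficiently small ball $B'$ centered at $0$, there is a smooth function $s$ such that on $\overline{B'_+}$:
\begin{enumerate}[(i)]
\item $m\le C_0s$ and $s\le\eta^2$;
\item $|W^\alpha s|\le\eta s^{1-|\alpha|/2}$ for $1\le|\alpha|\le2\kappa$, and $W_0s\le\eta$;
\item $s\le C_\eta m$ near $0$, and $s$ has a positive lower bound outside $\frac12B'$.
\end{enumerate}
Moreover, (i) and (ii) hold for $s+t$ in place of $s$, for all small $t>0$.
\end{lemma}

\begin{proof}
Let $\mu=\eta^2/8$ and $A=(\mu I-H(0))^{-1}$. The matrix $A$ is symmetric, and $(1+|H(0)|)^{-1}\le A\le\mu^{-1}$. Put
\[
s_0=z+\tfrac12A\nu\cdot\nu .
\]
For $z\geq0$ we have $s_0\le C_\eta m$ and $m\le C_0s_0$, with $C_0=2(1+|H(0)|)$. Also $W_is_0=(G\nu)_i$, where $G=I+HA$. Since $G(0)=\mu A$,
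\[
|G(0)\nu|^2\le\mu A\nu\cdot\nu\le2\mu s_0=\eta^2s_0/4 .
\]
At the origin, $W_0s_0=b(0)\le0$, and $W_jW_is_0=(\mu AH(0))_{ij}$ has modulus at most $\mu$. So if $B'$ is small, then on $\overline{B'_+}$ we have
\[
|W_is_0|\le\tfrac34\eta s_0^{1/2},\qquad s_0^{|\alpha|/2-1}|W^\alpha s_0|\le\tfrac12\eta\ \ (2\le|\alpha|\le2\kappa),\qquad W_0s_0\le\tfrac12\eta,\qquad s_0\le\tfrac12\eta^2 .
\]
Let $\psi$ be smooth, equal to $0$ near $0$ and to $1$ outside $\frac12B'$. Put $s=s_0+\lambda\psi^2$. We have $|W_i(\lambda\psi^2)|\le2\lambda^{1/2}|W_i\psi|\,s^{1/2}$, so all the assertions hold when $\lambda>0$ and $t$ are small.
\end{proof}

\begin{proposition}\label{P:decay}
For each $N\geq2$ there is a function $v$, smooth near $0$, such that $m^{-N}(u_0-v)$ is square integrable on some half-ball centered at $0$.
\end{proposition}

\begin{proof}[Proof in case (A)]
By Lemma \ref{L:formal} there is a smooth real $v$, vanishing for $z=0$, with $|L(u_0-v)|\lesssim m^N$ near $0$. Take $s$ and $B'$ from Lemma \ref{L:weight}, and write $L_0=L-c$. For $j\ge2$,
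\[
L_0s^j=js^{j-1}L_0s+j(j-1)s^{j-2}\sum(W_is)^2\le C_j\eta s^{j-1}.
\]
Since $L_0z=F$ and $z+|\nu|^2\le C_0s$, we also have
\[
L_0(zs^N)=Fs^N+2Ns^{N-1}\sum\nu_iW_is+zL_0s^N\le(F+C_N'\eta)s^N .
\]
These constants do not depend on $\eta$, and $F(0)<0$. Choose first $\eta$ and then $B'$ small. Then $\Phi=s^{N+1}+zs^N$ satisfies $L\Phi\le\frac12F(0)s^N$ on $B'_+$. On the flat part of $\partial B'_+$ we have $u_0-v=0\le\Phi$. On the spherical part, $\Phi$ has a positive lower bound. By the maximum principle, $|u_0-v|\le C\Phi$ on $B'_+$. Near $0$ this is $O(m^{N+1})$.
\end{proof}

\begin{proof}[Proof in case (B)]
Put $v_N=0$. Using Lemma \ref{L:formal}, choose successively $v_{N-1},\ldots,v_0$, smooth near $0$, with $P(z^\kappa v_l)-z^\kappa v_{l+1}-f_l=O(m^{\kappa N})$. Near $0$, the functions $R_l=u_l-z^\kappa v_l$ lie locally in $\HH$ and satisfy
\begin{equation}\label{E:rem}
PR_l=R_{l+1}+O(m^{\kappa N}),\qquad0\le l<N.
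\end{equation}
Take $s$ and a small ball $B'$ from Lemma \ref{L:weight}, and let $\sigma=(s+t)^{1/2}$ with $t>0$ small. Implicit constants below may depend on $N$, but not on $\eta$ or $t$. We take $\eta$ small enough to absorb the terms carrying a factor $\eta$. We have $|\nu|\lesssim\sigma\le\eta$, and
\begin{equation}\label{E:sigma}
|W^\alpha\sigma^p|\lesssim\eta\sigma^{p-|\alpha|},\qquad1\le|\alpha|\le\kappa,\quad|p|\le2\kappa N .
\end{equation}

Let $w\in\Cc(B'_+;\C^M)$. Since $\tr H=\sum W_j\nu_j$ is negative at $0$,
\[
\|w\|^2\lesssim-\int(\tr H)|w|^2=\sum_j\int\nu_j(W_j+\dv W_j)|w|^2\lesssim\|w\|\sum_j\|\sigma W_jw\|+\eta\|w\|^2 .
\]
Thus $\|w\|\lesssim\sum\|\sigma W_jw\|$. Apply this to $\sigma^{|\alpha|-\kappa}W^\alpha w$, and use \eqref{E:sigma}. By downward induction on $|\alpha|$ we obtain the Hardy inequality
\begin{equation}\label{E:Hardy}
\sum_{|\alpha|\le\kappa}\|\sigma^{|\alpha|-\kappa}W^\alpha w\|\lesssim\|w\|_\kappa .
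\end{equation}
In particular $\|w\|\lesssim\eta\|w\|_\kappa$, so the last term of \eqref{E:Garding} can be absorbed. By \eqref{E:sigma} and \eqref{E:Hardy},
\[
\|\sigma^{-p}W^\alpha(\sigma^pw)-W^\alpha w\|\lesssim\eta\|w\|_\kappa,\qquad|\alpha|\le\kappa,\quad|p|\le2\kappa N.
\]
Hence $\Q(\sigma^{-p}w,\sigma^pw)=\Q(w,w)+O(\eta\|w\|_\kappa^2)$, and therefore
\begin{equation}\label{E:twist}
\|w\|_\kappa^2\lesssim|\Q(\sigma^{-p}w,\sigma^pw)| .
\end{equation}

Now fix $\eta$ and $B'$, and take a real $\chi\in\Cc(B')$ equal to $1$ on $\frac12B'$. By density, \eqref{E:Hardy} and \eqref{E:twist} hold for $w=\sigma^{-p}\chi R_l$. By the Leibniz rule, $\Q(\sigma^{-p}w,\chi R_l)$ differs from $\langle\sigma^{-p}w,\chi PR_l\rangle$ by terms containing a derivative of $\chi$. On their support $\sigma$ is bounded below, so they are at most $C\|w\|_\kappa$, with $C$ independent of $t$. Also $|\langle\sigma^{-p}w,\chi PR_l\rangle|\le\|\sigma^{-\kappa}w\|\,\|\sigma^{\kappa-p}\chi PR_l\|$. We conclude that
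\[
\|\sigma^{-\kappa-p}\chi R_l\|\lesssim\|w\|_\kappa\lesssim\|\sigma^{\kappa-p}\chi PR_l\|+C .
\]
Use this with $p=(2(N-l)-1)\kappa$, for $l=N-1,\ldots,0$ in turn. Starting from $\chi R_N\in L^2$ and using \eqref{E:rem}, we find that $\|\sigma^{-2\kappa(N-l)}\chi R_l\|$ stays bounded as $t\to0$. So $s^{-\kappa N}\chi R_0\in L^2$. Since $s\le C_\eta m$ near $0$, we may take $v=z^\kappa v_0$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{T:tech}}

Fix $d\geq1$. Take $K\geq0$ from Proposition \ref{P:growth}, for derivatives of order at most $d+1$. Only then choose $N=(K+2)(d+n)$, and take $v$ from Proposition \ref{P:decay}. Put $R=u_0-v$.

For $x\in B_+$ close to $0$, let $\lambda=m(x)^{K+2}\le1$, and let $Q_x$ be the cube $x+[0,\lambda]^n\subset B_+$. Since $m$ is Lipschitz and $m(0)=0$, the function $m$ is comparable to $m(x)$ on $Q_x$. Taylor's formula and the equivalence of norms on polynomials of degree at most $d$ give, for $|\gamma|\le d$,
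\[
|\partial^\gamma R(x)|\lesssim\lambda^{-d-n/2}\|R\|_{L^2(Q_x)}+\lambda\sup_{Q_x}|\nabla^{d+1}R|\lesssim\lambda^{-d-n/2}m(x)^N+\lambda\,m(x)^{-K}\lesssim1 .
\]
So the derivatives of $u_0$ of order at most $d$ are bounded on a half-ball centered at $0$. Hence $u_0$ has a $C^{d-1}$ extension to its closure. Since $d$ was arbitrary, $u_0$ is smooth at $0$. \qed

\begin{center}
MSC 2020: 35H10 (Primary), 35H20, 35J70, 35B65, 35K08 (Secondary)

Keywords: H\"ormander vector fields; characteristic boundary points; Dirichlet problem; hypoellipticity; maximal subellipticity; heat kernel
\end{center}

\end{document}
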